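\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\DNA}{\mathscr{D}^{\mathrm{NA}}_m}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
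\numberwithin{equation}{section}

\begin{document}

\title{Anticanonically balanced metrics of high level and $K$-semistable degenerations of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which $\QQ$-Fano varieties admit an anticanonically balanced metric at a high level $m$. They are the $K$-semistable ones for which the quantised Futaki invariant of every $K$-semistable degeneration is nonnegative, and is zero only for products. The bound on the level depends only on the Hilbert function, and only on the dimension in the smooth case. It follows that existence is eventually periodic in $m$, and that the balanced varieties have a projective moduli space. We also construct a Fano manifold with finite automorphism group which is balanced at all high levels but has no K\"ahler--Einstein metric. Along the way we extend Hashimoto's Hilbert--Mumford criterion to singular varieties, and prove its consequence for the $\delta_m$-invariant algebraically.
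\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The anticanonically balanced metrics of Donaldson \cite{Don09} are finite dimensional substitutes for K\"ahler--Einstein metrics on a Fano manifold $X$. They are defined by hermitian forms on $H^0(X,-mK_X)$, and $m$ is called the level. If $X$ is K\"ahler--Einstein, they exist at all high levels provided that $\Aut(X)$ is finite \cite{BBGZ} or, more generally, that the higher Futaki invariants vanish \cite{BWN,DR}. In the other direction, Saito--Takahashi \cite{ST} proved that existence at all high levels forces $K$-semistability. They also showed that $K$-semistability is not enough, using Tian's deformations of the Mukai--Umemura threefold.

At a fixed level there are two algebraic criteria. Rubinstein--Tian--Zhang \cite{RTZ} proved that a balanced metric exists if the invariant $\delta_m$ of Fujita--Odaka \cite{FO} exceeds $1$, and that existence implies $\delta_m\ge1$. Hashimoto \cite[Theorem 1.1]{Has21}, completing \cite{ST}, proved that existence is equivalent to $F$-polystability. This means that the sum of the Ding invariant and the Chow weight is nonnegative for every very ample test configuration of exponent $m$, and vanishes only for products. He deduced that $\delta_m>1$ is equivalent to $F$-stability, and noted that no algebraic proof of this was known \cite{Has21,Has23}.

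These criteria do not tell us which manifolds are balanced when $m$ is large. The test configurations to be checked multiply as $m$ grows, and their central fibres can be very singular. The convergence $\delta_m\to\delta$ \cite{BJ} decides nothing when $\delta=1$. In particular, these results leave open whether balanced metrics at all high levels imply a K\"ahler--Einstein metric. We answer both questions.

\subsection{Statement of the results}

Let $X$ be a $\QQ$-Fano variety with Hilbert function $h(k)=h^0(X,-kK_X)$. By a \textbf{$K$-semistable degeneration} of $X$ we mean a special test configuration $\CX$ whose central fibre $\CX_0$ is $K$-semistable. Its \textbf{quantised Futaki invariant} $\Fut_m(\CX)$, due to Berman--Witt Nystr\"om \cite{BWN}, is minus the total weight of $\CC^*$ on $H^0(\CX_0,-mK_{\CX_0})$, which we divide by $mh(m)$. Our main result says that at high levels these degenerations are the only ones that matter.

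\begin{theorem}\label{thmain}
There is an integer $m_0$, depending only on $h$, such that the following hold for every $m\ge m_0$ and every $\QQ$-Fano variety $X$ with Hilbert function $h$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Suppose that $-mK_X$ is very ample. Then $X$ admits an anticanonically balanced metric at level $m$ if and only if $X$ is $K$-semistable and $\Fut_m(\CX)\ge0$ for every $K$-semistable degeneration $\CX$ of $X$, with equality only if $\CX$ is a product.
\item We have $\delta_m(X)\ge1$ (resp.~$>1$) if and only if $X$ is $K$-semistable and $\Fut_m(\CX)\ge0$ (resp.~$>0$) for every nontrivial $K$-semistable degeneration $\CX$ of $X$.
\end{enumerate}
\end{theorem}

Fano manifolds of dimension $n$ form a bounded family, so for them a single $m_0(n)$ works. If $X$ is $K$-polystable, smooth or not, the condition in (i) says that $\Aut_0(X)$ acts on $H^0(X,-mK_X)$ with determinant one.

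The degenerations in Theorem \ref{thmain} do not depend on $m$, and they all take place inside the stack $\CM_h$ of $K$-semistable $\QQ$-Fano varieties with Hilbert function $h$. This has the following consequences.

\begin{corollary}\label{crmain}
There are positive integers $r$ and $m_1\ge m_0$, depending only on $h$, with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For $m\ge m_1$, whether $X$ satisfies any one of the criteria in Theorem \ref{thmain} depends only on $m$ modulo $r$.
\item For $m\ge m_0$, the $\QQ$-Fano varieties with Hilbert function $h$ and $\delta_m\ge1$ form an open substack of $\CM_h$. It has a projective good moduli space, which maps to the $K$-moduli space. If $r$ divides $m$, the points of this space correspond to the varieties that are balanced at level $m$.
\end{enumerate}
\end{corollary}

It is natural to hope that the criterion in Theorem \ref{thmain} (i) forces $K$-polystability, so that the existence theorem of \cite{BBGZ} would have a converse. This is false, even for manifolds.

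\begin{theorem}\label{thex}
There is a Fano manifold $X$ of dimension $38$ with finite automorphism group which has no K\"ahler--Einstein metric, but which admits an anticanonically balanced metric at every sufficiently high level. It satisfies $\delta(X)=1$ and $\delta_m(X)>1$ for all large $m$.
\end{theorem}

The proofs use the following extension of Hashimoto's theorem. It allows singularities, and it settles the borderline case $\delta_m=1$ of \cite{RTZ} by a valuative condition.

\begin{theorem}\label{thfix}
Let $X$ be a $\QQ$-Fano variety with $-mK_X$ very ample. The following are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $X$ admits an anticanonically balanced metric at level $m$.
\item $X$ is $F$-polystable at level $m$.
\item $\delta_m\ge1$, and every prime divisor $E$ over $X$ with $A(E)=S_m(E)$ comes from a product test configuration.
\end{enumerate}
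The metric is then unique up to $\Aut_0(X)$. Moreover, $X$ is $F$-semistable (resp.~$F$-stable) at level $m$ if and only if $\delta_m\ge1$ (resp.~$\delta_m>1$).
\end{theorem}

Our proof of the last assertion, and of (ii)$\Leftrightarrow$(iii), is algebraic.

\begin{remark}
To prove Theorem \ref{thmain} we degenerate $X$ along a divisor computing $\delta_m$. This imitates what Blum--Liu--Zhou \cite{BLZ} do for $\delta$, and our use of boundedness to pass from $\delta\approx1$ to $\delta\ge1$ has a precedent in \cite{LXZ}. The central fibre is not known in advance to be normal or bounded, and the main new step is to compare $\delta_m$ with $\delta$ on it (Proposition \ref{ppkey}). For a fixed variety, estimates of order $1/m$ are due to Jin--Rubinstein--Tian \cite{JRT} and Peng \cite{Peng}; we need constants depending only on $h$. Since we appeal to boundedness, we obtain no explicit value of $m_0$.
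\end{remark}

\subsection{Organisation of the paper}

The analytic and algebraic definitions are collected in \S\ref{scdg} and \S\ref{scag}, and are related in \S\ref{scslope}. Theorem \ref{thfix}, Theorem \ref{thmain} and Corollary \ref{crmain} are proved, in this order, in \S\ref{scpf}. The example is constructed in \S\ref{scex}.

\section{Differential-geometric preliminaries}\label{scdg}

Throughout, $X$ is a \textbf{$\QQ$-Fano variety}, i.e.~a normal projective klt variety over $\CC$ with $-K_X$ ample. We write $n=\dim X$, $V=(-K_X)^n$, $R_k=H^0(X,-kK_X)$ and $N_k=h(k)=\dim R_k$. Thus $h(k)=Vk^n/n!+O(k^{n-1})$. A very ample divisor is understood to be Cartier.

A continuous metric $\phi$ on $-K_X$, written additively, defines a measure $e^{-\phi}$ on $X$. Its mass is finite because $X$ is klt, and we set $\mathscr{L}(\phi)=-\log\int_Xe^{-\phi}$.

Suppose that $-mK_X$ is very ample, and let $\CB_m$ be the symmetric space of positive definite hermitian forms on $R_m$. For $H\in\CB_m$ with orthonormal basis $\{s_i\}$ we put $\FS(H)=\frac1m\log\sum_i|s_i|^2$.

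\begin{definition}
The \textbf{quantised Ding functional} is
\[
\mathscr{D}_m(H)=\mathscr{L}(\FS(H))+\frac{1}{mN_m}\log\det H,
\]
where the determinant is taken in a fixed basis. We call $H$, or $\FS(H)$, \textbf{anticanonically balanced} at level $m$ if $H$ is a critical point of $\mathscr{D}_m$.
\end{definition}

The functional is invariant under scaling of $H$. Differentiating it shows that $H$ is balanced if and only if
\begin{equation}\label{eqbal}
H(s,s')=N_m\,e^{\mathscr{L}(\phi)}\int_X s\overline{s'}\,e^{-(m+1)\phi},\qquad\text{where }\phi=\FS(H).
\end{equation}
Given an $H_0$-orthonormal basis $\{s_i\}$ and $\lambda\in\mathbb{R}^{N_m}$, let $H_t$ be the form for which $\{e^{t\lambda_i/2}s_i\}$ is orthonormal. We call $\{H_t\}_{t\ge0}$ a \textbf{Bergman geodesic ray}. Every geodesic in $\CB_m$ has this form, and $d(H_0,H_t)=t|\lambda|$.

\section{Algebro-geometric preliminaries}\label{scag}

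A general reference for this section is \cite{Xu}.

\subsection{Valuations and the $\delta_m$-invariant}

A divisorial valuation is a positive rational multiple of $\ord_E$, for a prime divisor $E$ over $X$. We also use monomial valuations on log resolutions, and the trivial valuation. We write $A(v)$ for the log discrepancy and $v(s)$ for $v(\dv s)$.

A basis of a linear system $U$ is \textbf{compatible} with a filtration if each step of the filtration is spanned by basis elements. Any two filtrations have a common compatible basis (see \cite{AZ}). Let $\bar v(U)$ be the largest possible average of $v(s_i)$ over a basis $\{s_i\}$ of $U$. It is attained exactly by the bases compatible with the filtration by $v$. We put $S_m(v)=\bar v(R_m)/m$. For a big $\QQ$-divisor $L$ we put
\[
S(L;\ord_E)=\frac{1}{\vol L}\int_0^\infty\vol(L-\mu E)\,d\mu=\lim_{k}\frac1k\,\overline{\ord_E}\big(H^0(kL)\big),
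\]
extended homogeneously in the valuation, and $S(v)=S(-K_X;v)$. Then \cite{FO,BJ}
\[
\delta_m=\inf_E\frac{A(E)}{S_m(E)},\qquad\delta=\inf_E\frac{A(E)}{S(E)},
\]
and $X$ is $K$-semistable if and only if $\delta\ge1$. Equivalently, $\delta_m$ is the least log canonical threshold of a \textbf{basis type divisor} $\frac{1}{mN_m}\sum_i\dv s_i$. These divisors form a bounded family, so the infimum defining $\delta_m$ is attained.

\subsection{Test configurations and $F$-stability}

Let $\CX\to\CC$ be a normal test configuration for $X$, polarised by $-K_\CX$, whose central fibre $\CX_0=\dv t$ is integral. For a valuation $w$ on $X$, let $\tilde w(\sum f_jt^j)=\min_j(w(f_j)+j)$ be its Gauss extension. Then $\ord_{\CX_0}=\tilde v$ for a divisorial or trivial $v$, which we call the \textbf{valuation of $\CX$}.

We identify $s\in R_k$ with the rational section $s\otimes(dt/t)^{-k}$ of $-k(K_\CX+\CX_0)$. Computing its logarithmic order along $\tilde w$, first on $\CX$ and then on $X\times\CC$, gives
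\begin{equation}\label{eqord}
\tilde w\big(\dv_\CX(t^{-j}s)\big)-kA_{(\CX,\CX_0)}(\tilde w)=w(s)-kA(w)-j.
\end{equation}
Take $w=v$ and a basis $\{s_i\}$ of $R_k$ compatible with $v$. We see that the sections $t^{kA(v)-v(s_i)}s_i$ form a $\CC[t]$-basis of $H^0(\CX,-k(K_\CX+\CX_0))$. Their restrictions to $\CX_0$ therefore span a space
\[
W_k\cong\mathrm{gr}_vR_k,\qquad\dim W_k=h(k),
\]
on which $\CC^*$ acts with weights $v(s_i)-kA(v)$.

The test configuration is \textbf{special} if $(\CX,\CX_0)$ is plt. In that case $\CX_0$ is $\QQ$-Fano, $W_k=H^0(\CX_0,-kK_{\CX_0})$ by Kawamata--Viehweg vanishing, and
\begin{equation}\label{eqfut}
\Fut_m(\CX)=A(v)-S_m(v).
\end{equation}
The limit $A(v)-S(v)$ is the Futaki invariant of $\CX$, up to normalisation. It vanishes if $\CX_0$ is $K$-semistable.

Suppose now that $-mK_X$ is very ample. A basis $\{s_i\}$ of $R_m$ with real weights $\lambda_i$ defines a decreasing filtration of $R_m$. We set
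\[
\Phi_\lambda(v)=A(v)+\frac1m\max_i\big(\lambda_i-v(s_i)\big),\qquad
\DNA(\lambda)=\inf_v\Phi_\lambda(v)-\frac{1}{mN_m}\sum_i\lambda_i.
\]
Integral weights correspond to very ample test configurations of exponent $m$. For these, $\DNA(\lambda)$ is the sum of the Ding invariant and the Chow weight, by the valuative formula for the former \cite[\S7.7]{BHJ}; we normalise the Chow weight as in \cite{ST}. A rational $\lambda$ is \textbf{product} if its filtration is, up to shift and rescaling, the weight filtration of a one-parameter subgroup of $\Aut(X)$. It is \textbf{trivial} if all the $\lambda_i$ are equal.

\begin{definition}[\cite{ST,Has21}]
$X$ is \textbf{$F$-semistable} at level $m$ if $\DNA(\lambda)\ge0$ for every basis and all integral weights. It is \textbf{$F$-polystable} (resp.~\textbf{$F$-stable}) if in addition equality holds only for product (resp.~trivial) $\lambda$.
\end{definition}

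\subsection{Complements and boundedness}

We use two results from birational geometry.

\begin{theorem}[{\cite[Appendix A]{BLX}}]\label{thws}
Suppose that $0\le\Gamma\sim_\QQ-K_X$, that $(X,\Gamma)$ is log canonical, and that $A(E)=\ord_E\Gamma$. Then $\ord_E$ is the valuation of a normal test configuration $\CX$, polarised by $-K_\CX$, with integral central fibre.
\end{theorem}

\begin{theorem}[\cite{Jiang,BLX}]\label{thgap}
Given $n$ and $V$, there are $r\in\mathbb{N}$ and $\varepsilon>0$ with the following property. If a $\QQ$-Fano variety $X$ of dimension $n$ and volume $V$ has $\delta(X)>1-\varepsilon$, then $X$ is $K$-semistable and $-rK_X$ is very ample.
\end{theorem}

Indeed, those with $\delta\ge1/2$ are bounded by \cite{Jiang}, and $\min\{\delta,1\}$ is constructible in families by \cite[Theorem 1.1]{BLX}.

\section{Convexity and the slope formula}\label{scslope}

We allow several linear systems here, as this is needed in \S\ref{scex}. Let $L_a$ be finitely many globally generated line bundles with $\sum_ac_aL_a=-K_X$, where $c_a\in\QQ_{>0}$. Choose bases $\{s_{a,i}\}_i$ of $H^0(X,L_a)$ and real weights $\lambda_{a,i}$, and put
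\[
\phi_t=\sum_ac_a\log\sum_ie^{t\lambda_{a,i}}|s_{a,i}|^2,\qquad
\Phi(v)=A(v)+\sum_ac_a\max_i\big(\lambda_{a,i}-v(s_{a,i})\big).
\]

\begin{theorem}[{Berndtsson \cite{Ber15}; for singular $X$, \cite[\S5 and Appendix C]{BBEGZ}}]\label{thconv}
The function $\mathscr{L}(\phi_t)$ is convex. If it is affine on $[0,1]$, there is a holomorphic vector field on $X$ whose flow $g_t$ satisfies $g_t^*dd^c\phi_t=dd^c\phi_0$ for $t\in[0,1]$.
\end{theorem}

The next lemma is an elementary case of the slope formulae in \cite{Berman,BBJ}.

\begin{lemma}\label{lmslope}
Fix a log resolution of $X$ and of all the divisors $\dv s_{a,i}$. Then $\Phi$ attains its infimum at a valuation, possibly trivial, that is monomial on this resolution. Moreover $\lim_{t\to\infty}\mathscr{L}(\phi_t)/t=\inf\Phi$.
\end{lemma}

\begin{proof}
Retracting $v$ to a monomial valuation preserves every $v(s_{a,i})$ and does not increase $A(v)$. So it suffices to consider the finitely many cones of monomial valuations $v_y$, $y\in\mathbb{R}^p_{\ge0}$. On each of them $\Phi$ is continuous. It is also at least $A(v_y)$ minus a constant, since each $L_a$ is globally generated. Hence the infimum is attained.

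Cover the resolution by finitely many polydiscs, on each of which the boundary is $z_1\cdots z_p=0$ and every $s_{a,i}$ is a monomial times a unit. Substitute $|z_j|^2=e^{-ty_j}$. The integral of $e^{-\phi_t}$ over the polydisc is then comparable to $t^p\int_{\mathbb{R}^p_{\ge0}}e^{-t\Phi(v_y)}dy$, with constants independent of $t$. Laplace's method gives the limit.
\end{proof}

In particular $\mathscr{D}_m$ is geodesically convex, and its asymptotic slope along the ray with weights $\lambda$ is $\DNA(\lambda)$.

\section{Proof of the main results}\label{scpf}

\subsection{Proof of Theorem \ref{thfix}}

Fix a basis $\{s_i\}$ of $R_m$ and weights $\lambda$. A maximum is at least an average, so for every $v$
\begin{equation}\label{eqavg}
\Phi_\lambda(v)-\frac{1}{mN_m}\sum_i\lambda_i\ \ge\ A(v)-\frac{1}{mN_m}\sum_iv(s_i)\ \ge\ A(v)-S_m(v).
\end{equation}
Both inequalities are equalities exactly when the basis is compatible with $v$ and $\lambda_i-v(s_i)$ is independent of $i$. Thus $\delta_m\ge1$ implies $\DNA(\lambda)\ge0$ for all real $\lambda$. Conversely, the weights $\lambda_i=\ord_E(s_i)$ on a compatible basis give $\DNA(\lambda)\le A(E)-S_m(E)$. Hence $F$-semistability is equivalent to $\delta_m\ge1$.

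\begin{lemma}\label{lmzero}
Suppose that $\delta_m\ge1$ and $\DNA(\lambda)=0$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\lambda$ is a limit of rational weights $\lambda'$ on the same basis with $\DNA(\lambda')=0$.
\item If $\lambda$ is rational, its filtration is a shift of the filtration by a divisorial or trivial valuation $v$ with $A(v)=S_m(v)$.
\item For any such $v$, the weights $\lambda$ are product if and only if a positive multiple of $v$ is the valuation of a product test configuration.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a monomial minimiser $v$ of $\Phi_\lambda$, and let $\sigma$ be the cone of monomial valuations containing it in its relative interior. All three terms of \eqref{eqavg} vanish at $v$. The middle term is linear and nonnegative on $\sigma$, so it vanishes on $\sigma$. Hence for every $w\in\sigma$ the basis is compatible with $w$, we have $A(w)=S_m(w)$, and the weights $(w(s_i))$ have $\DNA=0$. Approximating $v$ by rational points of $\sigma$ proves (i). If $\lambda$ is rational, the $w\in\sigma$ for which $\lambda_i-w(s_i)$ is constant form a nonempty rational polyhedron. This gives (ii).

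In (iii) the ``if'' part is clear. Conversely, after rescaling and shifting, we may assume that $\lambda_i=u(s_i)-mA(u)$ for the valuation $u$ of a product test configuration $\CX$, with $\{s_i\}$ compatible with $u$. The sections $t^{-\lambda_i}s_i$ generate $-m(K_\CX+\CX_0)$, so \eqref{eqord} gives $\Phi_\lambda(w)=A_{(\CX,\CX_0)}(\tilde w)$. As $(\CX,\CX_0)$ is plt, $u$ is the only divisorial or trivial minimiser of $\Phi_\lambda$. But $v$ is a minimiser by the equality case of \eqref{eqavg}, so $v=u$.
\end{proof}

If $A(E)=S_m(E)$, then $S_m(E)>0$, so the filtration of $R_m$ by $\ord_E$ is nontrivial. The lemma therefore shows that $F$-stability is equivalent to $\delta_m>1$, and that (ii)$\Leftrightarrow$(iii) in Theorem \ref{thfix}. For the rest, let $G=\CC^*\cdot\Aut_0(X)$, an algebraic subgroup of $GL(R_m)$.

\begin{proof}[Proof of \textup{(ii)}$\Rightarrow$\textup{(i)}]
We follow the variational scheme of \cite{DR}. An element $g\in\Aut_0(X)$ changes $\mathscr{D}_m$ by a fixed multiple of $\log|\det g|$. The slopes along a one-parameter subgroup and along its inverse are both nonnegative, so $\det$ is trivial on every torus, and hence on $\Aut_0(X)$. Thus $\mathscr{D}_m$ is $G$-invariant.

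Suppose that it has no minimum. Fix $H_0$ and a minimising sequence $H^{(j)}$ with $\mathscr{D}_m(H^{(j)})\le\mathscr{D}_m(H_0)$. The orbit $G\cdot H_0$ is closed, so after moving $H^{(j)}$ by $G$ we may assume that $H_0$ is a nearest point of the orbit to $H^{(j)}$. The sequence is unbounded. A subsequence of the segments from $H_0$ to $H^{(j)}$ therefore converges to a ray $H_t$, with weights $|\lambda|=1$, such that
\[
d(H_t,G\cdot H_0)=t,\qquad\mathscr{D}_m(H_t)\le\mathscr{D}_m(H_0).
\]
Hence $\DNA(\lambda)=0$. By Lemma \ref{lmzero} (i) and $F$-polystability, there is a product $\lambda'$ on the same basis with $|\lambda-\lambda'|<1/2$. Let $H'_t$ be its ray.

Two rays that define the same filtration remain at bounded distance. Indeed, their bases differ by a matrix $(p_{ij})$ with $p_{ij}=0$ for $\lambda'_j<\lambda'_i$, and $(p_{ij}e^{t(\lambda'_i-\lambda'_j)/2})$ is bounded, as is its inverse. So $H'_t$ remains at bounded distance from $G\cdot H_0$. This gives $t\le t/2+O(1)$, which is absurd.
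\end{proof}

\begin{proof}[Proof of \textup{(i)}$\Rightarrow$\textup{(ii)} and of uniqueness]
A balanced $H_0$ minimises the convex function $\mathscr{D}_m$. Every filtration has a compatible $H_0$-orthonormal basis, so $X$ is $F$-semistable. Suppose that $\lambda$ is integral and $\DNA(\lambda)=0$. Then $\mathscr{D}_m$ is constant along the corresponding ray from $H_0$, so every $H_t$ is balanced and $\mathscr{L}(\FS(H_t))$ is affine.

By Theorem \ref{thconv}, $g_t^*\FS(H_t)-\FS(H_0)$ is constant on $X$. By \eqref{eqbal}, $g_t^*H_t$ is then a multiple of $H_0$, and taking determinants shows that the factor is exponential in $t$. Writing $\Lambda=\mathrm{diag}(\lambda_i)$, we get $e^{-t\Lambda}=e^{t\xi^*}e^{t\xi}$ for some $\xi\in\mathrm{Lie}(G)$. The terms of order $t$ and $t^2$ give $\xi+\xi^*=-\Lambda$ and $\xi\xi^*=\xi^*\xi$. So $-\Lambda/2$ is the hyperbolic part in the Jordan decomposition of $\xi$, and it lies in $\mathrm{Lie}(G)$ because $G$ is algebraic. Thus $\lambda$ is product.

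The same use of Theorem \ref{thconv} and \eqref{eqbal}, on the segment joining two balanced forms, shows that they lie in one $G$-orbit.
\end{proof}

\subsection{Two estimates for linear series}

From now on $-mK_X$ need not be Cartier. The first estimate is a uniform version of an inequality in \cite{BJ,JRT}.

\begin{lemma}\label{lmupper}
There is $C=C(h)$ such that $\delta_m(X)\ge1-C/m$ for all large $m$, uniformly for $K$-semistable $X$ with Hilbert function $h$.
\end{lemma}

\begin{proof}
Take $r$ as in Theorem \ref{thgap}. At a smooth point, choose local coordinates that are ratios of sections of $-rK_X$, and let $\nu$ be the associated lexicographic valuation with values in $\mathbb{Z}^n$. Then $\nu(R_{nr})\supset\{0,1\}^n$.

Let $U=\{s\in R_m\mid\ord_Es\ge\mu\}$. The Okounkov body of $-(m+nr)K_X-\mu E$ contains the convex hull of $\nu(U\cdot R_{nr})$. It therefore contains $\nu(U)+[0,1]^n$, which has volume $\dim U$. By \cite{LM},
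\[
n!\dim U\le\vol(-(m+nr)K_X-\mu E).
\]
Integrating in $\mu$ gives $n!\,mh(m)S_m(E)\le(m+nr)^{n+1}V\,S(E)$. The claim follows from $S(E)\le A(E)$.
\end{proof}

The second estimate goes the other way. Let $Z$ be a smooth projective variety with a fixed canonical divisor. For a $\QQ$-divisor $P$ on $Z$, put
\[
\Adj(P)=H^0(Z',K_{Z'}+\lceil P\rceil)\subset\CC(Z),
\]
where $Z'\to Z$ is a log resolution of $P$ and pullbacks are suppressed. This space is independent of $Z'$, by the corresponding fact for multiplier ideals \cite[\S9.2]{Laz}. It increases with $P$.

\begin{lemma}\label{lmadj}
If $\dim Z=n$ and $M$ is a big base point free divisor, then $\dim\Adj(P+nM)\ge\vol(P)/n!$ for every $\QQ$-divisor $P$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case of finitely many points being clear. For fixed $n$ we use induction on the least integer $\tau\ge0$ such that $P-\tau M$ is not big. If $\tau=0$ there is nothing to prove. Otherwise, by Fujita approximation \cite[\S11.4]{Laz}, we may pass to a higher model and decrease $P$, losing arbitrarily little volume. So we may assume that $P$ is nef and big, with simple normal crossing support. This does not increase $\tau$.

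Let $H\in|M|$ be general. Kawamata--Viehweg vanishing gives an exact sequence
\[
0\to\Adj\big((P-M)+nM\big)\to\Adj(P+nM)\to\Adj\big(P|_H+(n-1)M|_H\big)\to0.
\]
By the two induction hypotheses, the outer terms have dimension at least $\vol(P-M)/n!$ and $(P^{n-1}\cdot M)/(n-1)!$. Siu's inequality $\vol(P-M)\ge P^n-n\,P^{n-1}\cdot M$ \cite[Theorem 2.2.15]{Laz} completes the proof.
\end{proof}

\subsection{Degenerations along divisors computing $\delta_m$}

The following is the key step.

\begin{proposition}\label{ppkey}
There is $C=C(h)$ such that the following holds for all $m$ that are large in terms of $h$. Let $X$ have Hilbert function $h$, and let $c\in[1/2,1]$ be a rational number with $\delta_m(X)\ge c$. Let $v$ be either trivial, or of the form $\ord_E$ with $A(v)=cS_m(v)$. Then $v$ is the valuation of a special test configuration $\CX$, and $\delta(\CX_0)\ge c-C/m$.
\end{proposition}

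\begin{proof}
\emph{Step 1: the test configuration.}
Let $B$ be the basis type divisor of any basis of $R_m$ compatible with $v$. Then $(X,cB)$ is log canonical and $v(cB)=A(v)$. For a general $0\le B'\sim_\QQ-K_X$, the same holds for $\Gamma=cB+(1-c)B'$. Theorem \ref{thws} gives a test configuration $\CX$ with valuation $v$; if $v$ is trivial we take $\CX=X\times\CC$.

Let $\bar B$ and $\bar\Gamma$ be the closures in $\CX$ of $B\times\CC^*$ and $\Gamma\times\CC^*$. Since $v(\Gamma)=A(v)$, \eqref{eqord} shows that a section defining a multiple of $\Gamma$ extends to $\CX$ without zero or pole along $\CX_0$. So $(\CX,\CX_0+\bar\Gamma)$ is crepant birational to $(X\times\CC,X\times\{0\}+\Gamma\times\CC)$. In particular $(\CX,\CX_0+c\bar B)$ is log canonical, for every such $B$.

Let $f:\CZ\to\CX$ be a log resolution of $(\CX,\CX_0)$, and let $Z$ be the strict transform of $\CX_0$. Choose the canonical divisor so that $\CX_0$ is not a component of $K_\CX+\CX_0$, and write
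\[
\CL=-f^*(K_\CX+\CX_0)=-(K_\CZ+Z+\Theta),\qquad L=\CL|_Z=-(K_Z+\Theta|_Z).
\]
Then $L$ is nef and big with $L^n=V$. The pair $(Z,\Theta|_Z)$ is crepant to the normalisation $\CX_0^\nu$ with its different, which is an effective boundary.

We view $W_k$ as a space of rational functions $g$ on $Z$ with $\dv g+kL\ge0$, so that $W_kW_l\subset W_{k+l}$. Let $w$ be the order along a prime divisor $E'$ over $Z$. We write $A(w)$ for its log discrepancy with respect to $(Z,\Theta|_Z)$, and $w(g)$ for $w(\dv g+kL)$. We put $S_m(w)=\bar w(W_m)/m$ and $S(w)=S(L;w)$, which is positive.

\emph{Step 2: we have $A(w)\ge cS_m(w)$ for all $w$.}
A basis of $W_m$ consisting of $\CC^*$-eigenvectors lifts to a basis of $R_m$ compatible with $v$. By Step 1 and adjunction, $\CX_0^\nu$ with its different remains log canonical after adding $c$ times the basis type divisor of such a basis.

Now choose a basis of $W_m$ compatible with both $w$ and the weight filtration. Its initial terms form a basis of eigenvectors. So its basis type divisor degenerates under $\CC^*$ to one of the divisors just considered. Log canonicity is open in this family, by inversion of adjunction \cite{Kaw}, and it is preserved by $\CC^*$. The claim follows.

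\emph{Step 3: for some $k_1$ depending only on $h$, the map defined by $W_{k_1}$ is generically finite.}
Let $k\le m/2$ and $0\ne g\in W_k$, and put $j=\lfloor m/2k\rfloor\ge m/4k$. The subspace $g^jW_{m-jk}$ of $W_m$ has dimension $h(m-jk)\ge2^{-n-1}h(m)$ when $m$ is large. Hence $S_m(w)\ge2^{-n-3}w(g)/k$, and Step 2 gives
\[
w(g)\le2^{n+4}kA(w).
\]
Apply this to the order of vanishing at a general point $z\in Z$, for which $A(w)=n$. No nonzero element of $W_k$ vanishes at $z$ to order more than $2^{n+4}nk$.

Suppose that the image of the map defined by $W_k$ has dimension at most $n-1$. After division by one element that is nonzero at $z$, the elements of $W_k$ are pulled back from the image. They are then determined by their jets of order $2^{n+4}nk$ at a smooth point of the image. So
\[
h(k)\le\binom{2^{n+4}nk+n-1}{n-1}.
\]
Since $h$ grows like $k^n$, this fails for some $k_1$ depending only on $h$. We assume $m\ge2k_1$. On a higher model of $Z$, the moving part $M$ of $W_{k_1}$ is then big and base point free, and $k_1L-M$ is linearly equivalent to an effective $\QQ$-divisor.

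\emph{Step 4: a lower bound for $S_m(w)$.}
We first show that
\begin{equation}\label{eqlift}
\Adj((m+1)L)\subset W_m.
\end{equation}
The fractional part of $(m+1)\CL$ is $f$-exceptional, so together with $Z$ it has simple normal crossings. Also $\CL$ is nef and big over $\CC$. Hence $H^1(\CZ,K_\CZ+\lceil(m+1)\CL\rceil)=0$, and every section of $K_Z+\lceil(m+1)L\rceil$ lifts to a section of $K_\CZ+Z+\lceil(m+1)\CL\rceil$. This divisor pushes forward to $-m(K_\CX+\CX_0)$, which proves \eqref{eqlift}.

Let $\mu\ge0$ be rational, and work on a model of $Z$ on which $E'$ and $M$ appear. If $g\in\Adj((m+1)L-\mu E')$, comparing coefficients along $E'$ gives $w(g)>\mu-A(w)$. Put $m'=m+1-nk_1$. Lemma \ref{lmadj}, applied to $P=(m+1)L-\mu E'-nM$, gives
\[
\dim\{g\in W_m\mid w(g)>\mu-A(w)\}\ \ge\ \frac{\vol(m'L-\mu E')}{n!}.
\]
We integrate this over $\mu\ge A(w)$. The volume is at most $(m')^nV$ on the omitted interval $[0,A(w)]$, so
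\begin{equation}\label{eqlower}
m\,h(m)\,S_m(w)\ \ge\ \frac{(m')^nV}{n!}\big(m'S(w)-A(w)\big).
\end{equation}

\emph{Step 5: conclusion.}
We have $(m')^nV/(n!\,h(m))=1+O(1/m)$, with a constant depending only on $h$. So \eqref{eqlower} and Step 2 give
\[
A(w)\ge(c-C/m)\,S(w)>0
\]
for every $w$, once $m$ is large. Thus $\CX_0^\nu$ with its different is klt. By inversion of adjunction $(\CX,\CX_0)$ is plt, so $\CX$ is special. The last inequality now says that $\delta(\CX_0)\ge c-C/m$.
\end{proof}

\subsection{Proof of Theorem \ref{thmain} and Corollary \ref{crmain}}

\begin{proof}[Proof of Theorem \ref{thmain}]
Let $C$ be a constant that works in both Lemma \ref{lmupper} and Proposition \ref{ppkey}. Choose $m_0$ so that both apply for $m\ge m_0$ and $2C/m_0<\min\{\varepsilon,1/2\}$, where $\varepsilon$ is as in Theorem \ref{thgap}. We have the following two facts for $m\ge m_0$.
\begin{enumerate}
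\renewcommand{\labelenumi}{(\alph{enumi})}
\item If $\delta_m(X)\ge1$, then $X$ is $K$-semistable. This follows from Proposition \ref{ppkey} with $c=1$ and $v$ trivial, together with Theorem \ref{thgap}.
\item If $X$ is $K$-semistable and $\delta_m(X)\le1$, then every divisor computing $\delta_m$ comes from a $K$-semistable degeneration. Indeed $c=\delta_m\ge1-C/m$ by Lemma \ref{lmupper}. Proposition \ref{ppkey} gives a special $\CX$ with $\delta(\CX_0)\ge1-2C/m$, and Theorem \ref{thgap} applies to $\CX_0$.
\end{enumerate}
The conditions in (ii) are necessary by (a) and \eqref{eqfut}. Conversely, suppose that $X$ is $K$-semistable and $\delta_m<1$ (resp.~$\le1$). Applying (b) to a divisor computing $\delta_m$ gives a nontrivial $K$-semistable degeneration with $\Fut_m<0$ (resp.~$\le0$). This proves (ii).

When $\delta_m\ge1$, (b) and \eqref{eqfut} show that the divisors with $A(E)=S_m(E)$ are exactly those that come from $K$-semistable degenerations with $\Fut_m=0$. So (i) follows from (ii) and Theorem \ref{thfix}.
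\end{proof}

\begin{proof}[Proof of Corollary \ref{crmain}]
(i) Take $r$ as in Theorem \ref{thgap}. The $K$-semistable varieties with Hilbert function $h$, embedded by $|-rK|$, form a locally closed subset $U$ of a Hilbert scheme of $\PP^{N_r-1}$. Let $T\subset GL(N_r)$ be the diagonal torus. Every $K$-semistable degeneration is given by a point $x\in U$ and a cocharacter $\lambda$ of $T$ under which $x$ has a limit in $U$.

Consider the normal fan of the weight polytope of the Hilbert point $x$. Only finitely many fans occur as $x$ varies. The limit of $x$ is the same point $x_\sigma$ for all $\lambda$ in the relative interior of a cone $\sigma$. If $x_\sigma\in U$, the limits along the faces of $\sigma$ also lie in $U$, because $U$ is open in its closure.

On such a cone, $mN_m\Fut_m$ is the linear function of $\lambda$ given, up to sign, by the character of $\det H^0(-mK)$ at $x_\sigma$. This character is locally constant on the locus in $U$ fixed by the subtorus spanned by $\sigma$. By equivariant Riemann--Roch it is a polynomial in $m$ on each residue class modulo $r$. Evaluating on generators of the cones, we obtain finitely many quasi-polynomials in all. For $m\ge m_1$ their signs depend only on $m$ modulo $r$. These signs determine whether $\Fut_m\ge0$ on $\sigma$ and, if so, on which face it vanishes. This proves (i).

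(ii) The stack $\CM_h$ has a projective good moduli space $q:\CM_h\to M_h$ (see \cite{ABHX,LXZ,Xu}). The $K$-semistable degenerations are the maps $[\CC/\CC^*]\to\CM_h$. The integer $mN_m\Fut_m$ is the weight, for a suitable sign convention, of the line bundle $\ell_m$ on $\CM_h$ with fibre $\det H^0(X,-mK_X)^\vee$.

We apply relative GIT over a good moduli space \cite[\S5.6]{HL}. The points all of whose degenerations have nonnegative $\ell_m$-weight form an open substack. It has the good moduli space $\mathrm{Proj}\bigoplus_kq_*\ell_m^{\otimes k}$, which is projective over $M_h$. Its closed points are those whose degenerations of weight zero are all products. Theorem \ref{thmain} identifies these two conditions with the ones in the statement.
\end{proof}

\section{A balanced Fano manifold with no K\"ahler--Einstein metric}\label{scex}

\subsection{The construction}

Give $\PP^{40}$ the coordinates $x_0,\dots,x_{35},u_0,\dots,u_4$, and let $Q\subset\PP^5$ be the quadric $y_0^2+\dots+y_5^2=0$. Take general diagonal quadratic forms $q_1,\dots,q_5$ in $x$ and $q'_1,\dots,q'_5$ in $u$. Define $\CX\subset\PP^{40}\times Q\times\CC$ by
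\[
q_l(x)+t^2q'_l(u)=0\quad(l=1,\dots,5),\qquad\sum_{i=0}^4u_iy_i^2=0,
\]
and let $X$ be the fibre over $t=1$. The last equation defines a $\PP^{39}$-bundle over $Q$, on which the diagonal quadrics have no base point. By Bertini's theorem $X$ is smooth, of dimension $38$. By adjunction $-K_X=\CO(30,2)$, so $X$ is Fano.

Rescaling $u$ makes $\CX$ a test configuration for $X$. Put
\[
D=\{q_1=\dots=q_5=0\}\subset\PP^{35},\qquad
B=\Big\{\sum u_iy_i^2=0\Big\}\subset\PP^4\times Q,\qquad P=D\times B.
\]
Along $x=0$, the central fibre $X_0$ is locally the product of a smooth variety and the affine cone over the Fano manifold $D$. Elsewhere it is smooth. So $X_0$ is klt and singular, and $\CX$ is special and is not a product.

Blowing up the two fixed loci $x=0$ and $u=0$ turns $X_0$ into a $\PP^1$-bundle over $P$, as in the constructions of Koiso--Sakane \cite{KS}. Decomposing by the degree $j$ in $u$, we get
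\begin{equation}\label{eqdec}
W_k=\bigoplus_{j=0}^{30k}H^0(P,L_{j,k}),\qquad L_{j,k}=\CO_D(30k-j)\boxtimes\CO_B(j,2k).
\end{equation}
There are five variables $u_i$ and one equation linear in them, so by adjunction the $j$-th summand has weight $j-4k$.

The numbers have been chosen so that the Futaki invariant vanishes while a higher one does not, as happens in \cite{OSY}.

\begin{lemma}\label{lmcomp}
We have $\Fut_m(\CX)=\frac{391}{2790}m^{-2}+O(m^{-3})$.
\end{lemma}

\begin{proof}
Put $M=m+\frac12$ and $J=j+2$, so that $j-4m=J-4M$. We have $h^0(Q,\CO(k))=(k+1)(k+2)^2(k+3)/12$ and
\[
h^0(B,\CO(j,2m))=\tbinom{j+4}{4}h^0(Q,\CO(2m))-\tbinom{j+3}{4}h^0(Q,\CO(2m-2)).
\]
Up to a positive factor independent of $j$, this equals
\[
\binom{j+3}{3}(J+\psi),\qquad\psi=\frac{8M^3+10M}{8M^2+1}=M+\frac{9}{8M}+O(M^{-3}).
\]
The Hilbert series of $D$ is $(1+z)^5/(1-z)^{31}$. Write $\mathbb{E}$ for the average over pairs $(i,j)$, with $0\le i\le5$ and $0\le j\le l:=30m-i$, weighted by $\binom5i\binom{j+3}{3}\binom{l-j+30}{30}$. Then
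\begin{equation}\label{eqmean}
-m\Fut_m(\CX)=\frac{\mathbb{E}[(J-4M)(J+\psi)]}{\mathbb{E}[J+\psi]}.
\end{equation}

Fix $i$ and put $\gamma=l+\frac{35}{2}=30M+\frac52-i$. By Vandermonde's convolution, the weights sum over $j$ to $\binom5i\binom{l+34}{34}$, and the averages of $j$ and $j(j+4)$ are $4l/35$ and $l(l+35)/63$. Hence
\[
\mathbb{E}[J]=\frac{4}{35}\mathbb{E}[\gamma],\qquad\mathbb{E}[J^2]=\frac{1}{63}\mathbb{E}[\gamma^2]-\frac{31}{36}.
\]
Now $\binom{l+34}{34}$ is an even polynomial of degree $34$ in $\gamma$. For the weights $\binom5i$ alone, $\frac52-i$ is symmetric about $0$ with variance $\frac54$. Therefore
\[
\mathbb{E}[\gamma]=30M+\frac{17}{12M}+O(M^{-2}),\qquad\mathbb{E}[\gamma^2]=900M^2+\frac{345}{4}+O(M^{-1}).
\]
The numerator of \eqref{eqmean} is $\mathbb{E}[J^2]+(\psi-4M)\mathbb{E}[J]-4M\psi$. Up to $O(M^{-1})$ it equals
\[
\Big(\frac{100}{7}-\frac{72}{7}-4\Big)M^2+\Big(\frac{115}{84}-\frac{31}{36}\Big)+\Big(\frac{27}{7}-\frac{17}{35}\Big)-\frac92=-\frac{391}{630}.
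\]
The denominator is $\frac{31}{7}M+O(1)$, and the lemma follows.
\end{proof}

As $k\to\infty$, the distribution of $\tau=j/k$ in \eqref{eqdec} converges to the probability measure $\rho$ on $(0,30)$ with density proportional to $\tau^3(\tau+1)(30-\tau)^{30}$. By Lemma \ref{lmcomp}, $\rho$ has mean $4$.

\subsection{Stability of the central fibre}

Let $F$ be the product of $\PP^{30}$ and the flag manifold $\{\sum u_iz_i=0\}\subset\PP^4\times\PP^4$. Let $H_1,H_2,H_3$ be the hyperplane classes pulled back from $\PP^{30}$, from the $u$-space and from the $z$-space. Squaring the $x_j$ and the $y_i$ defines a Galois cover $\pi:P\to F$, whose group consists of sign changes.

We have $K_P=\pi^*(K_F+\Delta)$. Here $2\Delta$ is the pullback of $36$ hyperplanes in general position in $\PP^{30}$ and $6$ hyperplanes in general position in the $z$-space. Put
\[
L_\tau=(15-\tau/2)H_1+\tau H_2+H_3.
\]
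Then $L_{j,k}=k\pi^*L_{j/k}$ and $-K_F=L_4+18H_1+3H_3$.

\begin{lemma}\label{lmflag}
Every divisorial valuation $v$ on $F$ satisfies $A_{(F,\Delta)}(v)>\int S(L_\tau;v)\,d\rho(\tau)$.
\end{lemma}

\begin{proof}
First let $-K_F=\sum c_aL_a$ be any decomposition as in \S\ref{scslope}. We claim that
\begin{equation}\label{eqhom}
A_F(v)\ge\sum_ac_a\,\bar v\big(H^0(F,L_a)\big).
\end{equation}
The group $SU(31)\times SU(5)$ acts transitively on $F$ and irreducibly on each $H^0(F,L_a)$. Choose bases compatible with $v$ and orthonormal for invariant hermitian forms, and put $\lambda_{a,i}=v(s_{a,i})$. By Schur's lemma, the derivative of $\mathscr{L}(\phi_t)$ at $t=0$ is the right hand side of \eqref{eqhom}. By Theorem \ref{thconv} and Lemma \ref{lmslope}, this derivative is at most $\Phi(v)=A_F(v)$. This proves the claim.

Put
\[
e(v)=18\,\bar v(H^0(H_1))+3\,\bar v(H^0(H_3))-v(\Delta).
\]
Let $\rho'$ be a probability measure on $(0,30)$ with mean $4$. We claim that
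\begin{equation}\label{eqmeas}
A_{(F,\Delta)}(v)\ge\int S(L_\tau;v)\,d\rho'(\tau)+e(v).
\end{equation}
Suppose first that $\rho'$ has finitely many atoms $\tau_a$ with masses $p_a$, all rational. Apply \eqref{eqhom} to $-K_F=\sum(p_a/k)(kL_{\tau_a})+18H_1+3H_3$, and let $k\to\infty$ through divisible values. The general case follows by approximation, since $S(L_\tau;v)$ is bounded and continuous in $\tau$.

Any $31$ of the $36$ hyperplanes form a basis of $H^0(H_1)$, and any $5$ of the $6$ form a basis of $H^0(H_3)$. Averaging over these bases shows that $e(v)\ge0$. If $e(v)>0$ we are done. If $e(v)=0$, then $v$ takes a single value on the hyperplanes of each family. That value is $0$, since they have no common point, and so $v(\Delta)=0$.

For this last case we show that $A_F(v)>S(L_4;v)$. Let $\theta$ be the invariant semipositive form in the class $18H_1+3H_3$. The invariant K\"ahler form $\omega\in c_1(L_4)$ solves $\mathrm{Ric}(\omega)=\omega+\theta$. By \cite[\S6]{Ber15}, any other solution is the pullback of $\omega$ by an element of $\Aut_0(F)$ preserving $\theta$. Such an element preserves the Fubini--Study forms of $\PP^{30}$ and of the $z$-space, so it is unitary and preserves $\omega$. The solution is therefore unique. By \cite[Theorem A]{BBJ}, uniqueness implies $\inf_vA_F(v)/S(L_4;v)>1$.

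By continuity, $A_{(F,\Delta)}(v)>\int S(L_\tau;v)\,d\rho_1$ for the uniform probability measure $\rho_1$ on a short interval centred at $4$. For small $\eta>0$ we can write $\rho=\eta\rho_1+(1-\eta)\rho'$, where $\rho'$ is a probability measure with mean $4$. Applying \eqref{eqmeas} to $\rho'$ finishes the proof.
\end{proof}

\begin{proposition}\label{pppoly}
$X_0$ is $K$-polystable, and the given $\CC^*$ is a maximal torus of $\Aut(X_0)$.
\end{proposition}

\begin{proof}
Let $G$ be the group generated by $\CC^*$ and the sign changes. By \cite[Theorem 1.1]{Zhuang}, it suffices to check $K$-polystability on $G$-equivariant special test configurations, and hence on $G$-invariant divisorial valuations $w$. Let $w'$ be the restriction of $w$ to $\CC(X_0)^{\CC^*}=\CC(P)$.

Put $\zeta=u_0/x_0$. A section $s\in H^0(P,L_{j,k})\subset W_k$ has the form $s'\otimes\zeta^{j-4k}(d\zeta/\zeta)^{-k}$, where $s'$ is a rational section of $-kK_P$. As in \eqref{eqord}, we get
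\[
w(s)-kA_{X_0}(w)=w'(s)-kA_P(w')+b\,(j-4k),
\]
where $b$ depends only on $w$. Average this over a compatible basis of eigenvectors, divide by $k$, and let $k\to\infty$. Since $\rho$ has mean $4$,
\[
A_{X_0}(w)-S(w)=A_P(w')-\int S(\pi^*L_\tau;w')\,d\rho(\tau).
\]
If $w'$ is trivial, then $w$ comes from the $\CC^*$-action and both sides vanish. Otherwise $w'$ is Galois invariant, so it is the only extension of its restriction $v$ to $\CC(F)$. Then $A_P(w')=A_{(F,\Delta)}(v)$ and $S(\pi^*L_\tau;w')=S(L_\tau;v)$, and the right hand side is positive by Lemma \ref{lmflag}. So $X_0$ is $K$-polystable.

A torus containing $\CC^*$ acts on $P$, and the identity component of the kernel of this action is $\CC^*$. So it remains to see that $\Aut_0(P)$ is trivial. The smooth complete intersection $D$ is not a quadric, and has no vector fields. The group $\Aut_0(B)$ acts on $\PP^4$ and on $Q$, preserving the equation of $B$. It therefore preserves the linear system spanned by the $y_i^2$, and the six branch hyperplanes of the resulting finite map $Q\to\PP^4$. These are in general position, so $\Aut_0(B)$ is trivial.
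\end{proof}

\subsection{Proof of Theorem \ref{thex}}

By Proposition \ref{pppoly} and the openness of $K$-semistability \cite{BLX}, $X$ is $K$-semistable. It is not $K$-polystable, because $\CX$ is a $K$-semistable degeneration that is not a product. Hence $\delta(X)=1$, and $X$ has no K\"ahler--Einstein metric \cite{Berman}.

Let $v$ be the valuation of $\CX$, and let $v'$ be the valuation of any nontrivial $K$-semistable degeneration $\CX'$ of $X$. The stack $\CM_h$ is $\Theta$-reductive \cite[\S5]{ABHX} (see also \cite[\S3]{LWX}). This implies that the filtration induced by $v'$ on $\bigoplus_kW_k=\bigoplus_k\mathrm{gr}_vR_k$ is that of a $\CC^*$-equivariant $K$-semistable degeneration of $X_0$. By Proposition \ref{pppoly}, this degeneration is a product, given by a multiple $b$ of the $\CC^*$-action. So for every $k$, a basis $\{s_i\}$ of $R_k$ compatible with both $v$ and $v'$ satisfies
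\[
v'(s_i)-kA(v')=b\,\big(v(s_i)-kA(v)\big).
\]
We have $b\ne0$, since $\CX'$ is nontrivial. If $b<0$, the two filtrations are opposite, and they define a grading that identifies $\bigoplus R_k$ with $\bigoplus W_k$. This would give $X\cong X_0$, which is false. Hence $b>0$.

By Lemma \ref{lmcomp}, $\Fut_m(\CX')=b\Fut_m(\CX)>0$ for all $m$ beyond a bound independent of $\CX'$. Theorem \ref{thmain} now shows that, for all large $m$, we have $\delta_m(X)>1$ and $X$ is balanced at level $m$.

Finally, fix such an $m$. By \eqref{eqavg}, $\mathscr{D}_m$ has positive slope along every nontrivial ray, so by convexity it is proper modulo scaling. It is invariant under $\Aut_0(X)$, as we saw in the proof of Theorem \ref{thfix}. The connected affine group $\Aut_0(X)$ is thus compact, and hence trivial. So $\Aut(X)$ is finite. \qed

\end{document}
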